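# Residually finite-dimensional crossed products beyond amenable actions, and property FD for $\mathbb Z^2\rtimes SL_2(\mathbb Z)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shulman and Skalski characterized the residually finite-dimensional (RFD) crossed products by amenable actions. We characterize RFD crossed products for arbitrary actions of groups with the local lifting property. We also show that their periodic-point criterion holds for a class of non-amenable actions, and that this class contains the action of $SL_2(\mathbb Z)$ on the torus. Consequently $\mathbb Z^2\rtimes SL_2(\mathbb Z)$ has property FD, and its full C\*-algebra is RFD. In contrast, the full C\*-algebra of an explicit group $\mathbb Z^4\rtimes F_2$ is not RFD. The main step is a rigidity theorem for singular quasi-invariant measures in the plane.

## 1. Introduction

Groups are discrete, crossed products and group C\*-algebras are full, and covariant representations are nondegenerate. A C\*-algebra is *RFD* if its finite-dimensional representations separate points. A group $G$ has *property FD* [LS] if its unitary representations with finite image separate the points of $C^*(G)$.

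Let $\alpha$ be an action of $G$ on a C\*-algebra $A\neq0$. Write $\operatorname{Per}(A)$ for the set of primitive ideals that have finite codimension and finite $G$-orbit.

### Previous results

To my knowledge, the strongest general result is the following. It extends theorems of Tomiyama and of Bekka and Louvet [BL].

**Theorem** (Shulman–Skalski [SS, Theorem A]). *If the action is amenable, then $A\rtimes G$ is RFD if and only if $G$ is maximally almost periodic and $\operatorname{Per}(A)$ is dense in $\operatorname{Prim}(A)$.*

Shulman and Skalski ask two questions about the non-amenable case [SS, §3.6].

1. For commutative $A$, can amenability be replaced by the assumption that $C^*(G)$ is RFD?
2. Is $C^*(\mathbb Z^2\rtimes SL_2(\mathbb Z))$ RFD?

Lubotzky and Shalom [LS] proved FD for virtually free groups and surface groups. Fournier-Facio and Willett [FW] recently established both FD and Kirchberg's local lifting property (LLP) for finitely generated 3-manifold groups, limit groups, virtually free-by-cyclic groups and others. Their examples are a-T-menable. They ask whether a group with property (T) relative to an infinite subgroup can have FD, or even an RFD C\*-algebra.

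### New results

For an invariant set $\Pi\subset\operatorname{Per}(A)$, let $B_\Pi=\prod_{J\in\Pi}A/J$ with the induced action, and let $\iota_\Pi:A\to B_\Pi$ be the natural map. We omit the subscript when $\Pi=\operatorname{Per}(A)$. A covariant representation $(\pi,u)$ on $H$ *extends to $B_\Pi$* if there is a unital completely positive (ucp) map $\varphi:B_\Pi\to\mathcal B(H)$, equivariant for $\operatorname{Ad}u$, with $\varphi\circ\iota_\Pi=\pi$.

Let $\mathcal T$ be the set of states of $A$ that are weak\* limits of invariant tracial states with finite-dimensional GNS representation. Each $\tau\in\mathcal T$ has an invariant central support projection $z_\tau\in A^{**}$. Put $z=\bigvee_{\tau\in\mathcal T}z_\tau$.

**Definition.** The action is *amenable off periodic traces* if the action on $(1-z)A^{**}$ is amenable.

Amenability of the action on $A$ means amenability on all of $A^{**}$, so it implies this condition.

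**Theorem A.** *Suppose $C^*(G)$ has the LLP, and let $G$ act on $A\ne0$. Consider the conditions:*

1. *$A\rtimes G$ is RFD.*
2. *$C^*(G)$ is RFD and every covariant representation extends to $B$.*
3. *$C^*(G)$ is RFD and $\operatorname{Per}(A)$ is dense in $\operatorname{Prim}(A)$.*

*For every action, $(1)\Leftrightarrow(2)\Rightarrow(3)$. If the action is amenable off periodic traces, all three are equivalent.*

This contains the Shulman–Skalski theorem. For an amenable action, either of their conditions gives $\operatorname{Per}(A)\ne\emptyset$, which forces $G$ to be amenable [SS, §3.5]. Then $C^*(G)$ has the LLP, and it is RFD exactly when $G$ is maximally almost periodic [BL].

The next theorem answers their second question, and also the question from [FW] above, since $(\mathbb Z^2\rtimes SL_2(\mathbb Z),\mathbb Z^2)$ has relative property (T).

**Theorem B.** *The action of every subgroup of $GL_2(\mathbb Z)$ on $C(\mathbb T^2)$ is amenable off periodic traces.*

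*If $C^*(G)$ has the LLP, then for every action of $G$ on $\mathbb Z^2$:*

- *$C^*(\mathbb Z^2\rtimes G)$ is RFD if and only if $C^*(G)$ is;*
- *$\mathbb Z^2\rtimes G$ has FD if and only if $G$ does.*

*In particular, $\mathbb Z^2\rtimes SL_2(\mathbb Z)$ has FD and $C^*(\mathbb Z^2\rtimes SL_2(\mathbb Z))$ is RFD.*

Most of the work goes into the following theorem. Here $\mathbb P^1$ is the real projective line, on which affine maps act through their linear parts.

**Theorem C.** *Let $\Gamma$ be a countable group of area-preserving affine maps of $\mathbb R^2$. Let $\mu$ be a $\Gamma$-quasi-invariant probability measure that is nonatomic and singular to Lebesgue measure. Then there is a measurable map $\eta:\mathbb R^2\to\operatorname{Prob}(\mathbb P^1)$ with $\eta_{gx}=g_*\eta_x$ for all $g\in\Gamma$ and $\mu$-a.e. $x$.*

Rigidity on the torus was known for invariant measures [Bu] and stationary measures [BFLM, BQ]. Hochman and Rapaport [HR] obtained a direction field for totally irreducible, non-conformal self-affine measures of dimension less than two. Theorem C makes no assumption on dimension or on Radon–Nikodym derivatives.

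The first question of Shulman and Skalski has a negative answer. In particular, the extra hypothesis in Theorem A cannot be dropped, even for commutative $A$.

**Theorem D.** *There is an explicit action of $F_2$ on $\mathbb T^4$ by automorphisms for which $C(\mathbb T^4)\rtimes F_2=C^*(\mathbb Z^4\rtimes F_2)$ is not RFD, although periodic points are dense.*

Section 7 gives an application to countable Borel equivalence relations. Whether an infinite property (T) group can have FD is not settled here.

**Sources of the methods.** Section 2 combines Kirchberg's tensor product theorem [Ki] with extension arguments of the kind used by Buss, Echterhoff and Willett [BEW]. Section 3 uses classical entropy computations for the heat flow (compare [Vi]) and Eldan's stochastic localization [El]. The use of Galois conjugation in Theorem D is in the spirit of examples of Cornulier [Co].

## 2. Proof of Theorem A

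An action on a von Neumann algebra $M$ is *amenable* [AD, Théorème 3.3] if there is a net of finitely supported functions $\xi_i:G\to Z(M)$ such that
$$\sum_h|\xi_i(h)|^2\le1,\qquad \sum_h\xi_i(gh)^*\alpha_g(\xi_i(h))\to1\quad\text{ultraweakly for each }g. \tag{2.1}$$

We use two known facts.

- A ucp map that is equivariant for a unitary representation integrates to a ucp map on the full crossed product [BEW, §4].
- If a C\*-algebra $D$ has the LLP, then $\mathcal B(K)\otimes_{\max}D=\mathcal B(K)\otimes_{\min}D$ for every Hilbert space $K$ ([Ki]; [BO, Corollary 13.2.5]).

Write $\delta_g$ for the canonical unitaries, and $\bar\pi$ for the normal extension of $\pi$ to $A^{**}$.

If $I\subset A$ is an invariant ideal of finite codimension, the primitive ideals containing $I$ form a finite invariant set $O\subset\operatorname{Per}(A)$, and $A/I=B_O$. Thus
$$A\to A/I\ \text{ factors equivariantly through }\ \iota:A\to B. \tag{2.2}$$

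**Lemma 2.1.** *For an invariant set $\Pi\subset\operatorname{Per}(A)$, the following are equivalent:*

*(a) $\iota_\Pi\rtimes G$ is injective;*

*(b) every covariant representation extends to $B_\Pi$.*

*They are implied by:*

*(c) there is an equivariant ucp map $B_\Pi\to A^{**}$ sending $\iota_\Pi(a)$ to $a$ for all $a\in A$.*

*If $G$ is countable and $A=C(X)$ with $X$ compact metrizable, all three are equivalent.*

*Proof.* Assume (a). By Arveson's theorem, $\pi\rtimes u$ extends to a completely positive contraction $\psi$ on $B_\Pi\rtimes G$. Its multiplicative domain contains $A\rtimes G$, so $\psi(\delta_g)\pi(a)=u_g\pi(a)$. Nondegeneracy gives $\psi(\delta_g)=u_g$. Hence $\psi$ is unital, each $\delta_g$ lies in its multiplicative domain, and $\psi|_{B_\Pi}$ is equivariant. This proves (b).

Conversely, an extension $\varphi$ gives $\pi\rtimes u=(\varphi\rtimes u)\circ(\iota_\Pi\rtimes G)$, so (b) implies (a). Composing with $\bar\pi$ shows that (c) implies (b).

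For the last assertion, choose a maximal family $(\mu_j)$ of pairwise singular quasi-invariant probability measures on $X$. A probability measure singular to all the $\mu_j$ could be averaged over the countable group $G$, with positive weights, to contradict maximality. Hence
$$C(X)^{**}=\prod_jL^\infty(\mu_j). \tag{2.3}$$
Apply (b) to the Koopman covariant representation on $L^2(\mu_j)$. Since $B_\Pi$ is commutative and $\iota_\Pi(A)$ lies in the multiplicative domain, the range of the extension commutes with $C(X)$. It therefore lies in $L^\infty(\mu_j)$. The product of these maps gives (c). ∎

For an orbit $O\subset\operatorname{Per}(A)$, let $\kappa_O$ be the covariant representation on the finite-dimensional space $\bigoplus_{J\in O}L^2(A/J,\operatorname{Tr})$. The algebra acts by left multiplication, and $g$ acts by the isomorphisms $A/J\to A/\alpha_g(J)$. For a unitary representation $\sigma$ of $G$, let $\kappa_O\otimes\sigma$ be the covariant representation in which $A$ acts on the first factor and $G$ acts diagonally.

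**Lemma 2.2.** *Suppose $C^*(G)$ has the LLP and $\iota_\Pi\rtimes G$ is injective. If a family $\mathcal S$ of representations separates the points of $C^*(G)$, then the representations $\kappa_O\otimes\sigma$, with $O\subset\Pi$ and $\sigma\in\mathcal S$, separate the points of $A\rtimes G$.*

*Proof.* Let $K=\bigoplus_{J\in\Pi}L^2(A/J,\operatorname{Tr})$, and let $w$ be the representation of $G$ on $K$ described above. Then $B_\Pi\subset\mathcal B(K)$ equivariantly. Compress an operator to each summand and apply the trace-preserving conditional expectation onto the left multiplications. This defines an equivariant conditional expectation $\mathcal B(K)\to B_\Pi$.

As in the proof of (b)⇒(a), it follows that $B_\Pi\rtimes G$ embeds in
$$\mathcal B(K)\rtimes_{\operatorname{Ad}w}G\cong\mathcal B(K)\otimes_{\max}C^*(G)=\mathcal B(K)\otimes_{\min}C^*(G).$$
The resulting embedding of $A\rtimes G$ is $a\delta_g\mapsto\iota_\Pi(a)w_g\otimes\delta_g$. Now represent $C^*(G)$ faithfully by $\bigoplus_{\sigma\in\mathcal S}\sigma$. ∎

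**Lemma 2.3.** *If the action is amenable off periodic traces and $\operatorname{Per}(A)$ is dense, then $\iota\rtimes G$ is injective.*

*Proof.* Density means that $\iota$ is injective. Let $b\in\ker(\iota\rtimes G)$, and let $(\pi,u)$ be a covariant representation on $H$. We show that $(\pi\rtimes u)(b)=0$. The subspaces $\bar\pi(1-z)H$ and $\bar\pi(z_\tau)H$, for $\tau\in\mathcal T$, reduce $(\pi,u)$ and have dense span. It therefore suffices to treat two cases.

*Case 1: $\bar\pi(z)=0$.* Take $\xi_i$ as in (2.1) for $(1-z)A^{**}$. Define contractions $V_i:H\to H\otimes\ell^2G$ by $V_i\zeta=\sum_h\bar\pi(\xi_i(h))\zeta\otimes e_h$. Then
$$V_i^*(\pi(a)u_g\otimes\lambda_g)V_i\to\pi(a)u_g\quad\text{weakly}.$$
By Fell absorption, $\pi\rtimes u$ factors through $A\rtimes_rG$. This algebra embeds in $B\rtimes_rG$, where the image of $b$ is zero.

*Case 2: $\bar\pi(z_\tau)=1$ for some $\tau\in\mathcal T$.* By (2.2), the finite-dimensional traces approximating $\tau$ extend to invariant tracial states of $B$. A cluster point $\tilde\tau$ of these extensions is an invariant tracial state with $\tilde\tau\circ\iota=\tau$.

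Let $N=\pi_{\tilde\tau}(B)''$, and let $M\subset N$ be the weak closure of the image of $A$. The trace is faithful on $N$ and $\|\tau\|=1$. Hence $M$ contains the unit of $N$, and $M\cong z_\tau A^{**}$ equivariantly. The trace-preserving conditional expectation $N\to M$ is equivariant by uniqueness. Thus
$$B\to N\to M\cong z_\tau A^{**}\xrightarrow{\ \bar\pi\ }\mathcal B(H)$$
extends $(\pi,u)$, and so $(\pi\rtimes u)(b)=0$. ∎

*Proof of Theorem A.* Assume (1). By (2.2), each finite-dimensional representation of $A\rtimes G$ factors through $\iota\rtimes G$. So this map is injective, and Lemma 2.1 gives the extension property.

Fix a nonzero finite-dimensional covariant representation $(\pi,u)$. Every unitary representation $\sigma$ of $G$ is contained in $u\otimes\bar u\otimes\sigma$, which is covariant for $\pi\otimes1\otimes1$. Hence $C^*(G)$ embeds in the multiplier algebra $M(A\rtimes G)$. The canonical extensions of the finite-dimensional representations of $A\rtimes G$ separate the points of this algebra. This proves (2).

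Lemmas 2.1 and 2.2 give (2)⇒(1). Condition (2) makes $\iota$ injective, which gives (3). Under the additional hypothesis, Lemmas 2.3 and 2.1 give (3)⇒(2). ∎

## 3. Gaussian entropy as a function of the covariance

The idea behind Theorem C is as follows. The entropy of a Gaussian smoothing, integrated over scales, is almost convex as a function of the shape of the Gaussian. For a nonatomic singular measure its Laplacian diverges. Minimizing a pointwise version of this function selects an equivariant point or segment in the closed hyperbolic plane.

For a $2\times2$ matrix $M$, let $|M|$ be its Hilbert–Schmidt norm and $M^\circ=M-\frac12(\operatorname{tr}M)I$.

Let $\mathbb H$ be the set of positive definite matrices of determinant one. This is the hyperbolic plane. Matrices $b$ of determinant $\pm1$ act isometrically by $b\cdot Q=bQb^{\mathsf T}$, and the unit-speed geodesics are $r\mapsto b\cdot\operatorname{diag}(e^r,e^{-r})$. In particular,
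$$P\ge e^{-d(P,Q)}Q\qquad(P,Q\in\mathbb H). \tag{3.1}$$

For positive definite $Q$, let $\gamma_Q$ be the centred Gaussian density with covariance $Q$, and put $p^\nu_Q=\nu*\gamma_Q$. For a compactly supported probability measure $\nu$, writing $p=p^\nu_Q$, define
$$h_\nu(Q)=-\int p\log p,\qquad C=I+Q^{1/2}(\nabla^2\log p)Q^{1/2},\qquad e_\nu(Q)=\int|C^\circ|^2p .$$
If $X\sim\nu$ and $N\sim\gamma_Q$ are independent, direct differentiation gives
$$C(y)=Q^{-1/2}\operatorname{Cov}(X\mid X+N=y)\,Q^{-1/2}\ge0. \tag{3.2}$$

Locally uniformly in $Q$, the function $p$ and its derivatives have Gaussian decay, while $\log p$ and its derivatives grow at most polynomially. This justifies the differentiations and integrations by parts below.

Both $h$ and $e$ are unchanged when $(\nu,Q)$ is replaced by $(b_*\nu,bQb^{\mathsf T})$ with $|\det b|=1$. Indeed, $C$ is then conjugated by an orthogonal matrix. By (3.2) and dominated convergence, $e_\nu(Q)$ is weakly continuous in $\nu$ among measures supported in a fixed ball.

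For $Q\in\mathbb H$ put
$$\Phi^T_\nu(Q)=\int_0^Th_\nu(e^{-s}Q)\,ds,\qquad \mathcal E^T_\nu(Q)=\int_0^Te_\nu(e^{-s}Q)\,ds .$$

**Lemma 3.1.** *The second derivative of $\Phi^T_\nu$ along every unit-speed geodesic is at least $-1$. Its hyperbolic Laplacian satisfies $\Delta\Phi^T_\nu\ge\mathcal E^T_\nu-2$.*

*Proof.* Take the covariance $\operatorname{diag}(v_1,v_2)$ and put $\ell=\log p$. Subscripts on $p$ and $\ell$ denote spatial derivatives. The heat equation gives $\partial_{v_i}p=\frac12p_{ii}$ and $\partial_{v_i}\ell=\frac12(\ell_{ii}+\ell_i^2)$. Hence
$$\partial_{v_i}h=\tfrac12\int\ell_i^2p=-\tfrac12\int\ell_{ii}p .$$
Since $1+v_i\ell_{ii}=C_{ii}\ge0$, we have $0\le v_i\partial_{v_i}h\le\frac12$. Next,
$$\begin{aligned}
\partial_{v_2}\int\ell_1^2p&=\int\ell_1(\ell_{122}+2\ell_2\ell_{12})p+\int(\ell_{12}^2+\ell_1\ell_{122})p\\
&=2\int\ell_1(\ell_{12}p)_2+\int\ell_{12}^2p=-\int\ell_{12}^2p .
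\end{aligned}$$
Set $v_1=e^{r-s}$ and $v_2=e^{-r-s}$. Then $-1\le\partial_sh\le0$, and
$$(\partial_r^2-\partial_s^2)h=-4v_1v_2\,\partial_{v_1}\partial_{v_2}h=2\int C_{12}^2\,p .$$
Integrating in $s$ gives
$$\partial_r^2\,\Phi^T_\nu(\operatorname{diag}(e^r,e^{-r}))\ge2\int_0^T\!\Big(\int C_{12}^2\,p\Big)ds-1 .$$
By invariance, this proves the first assertion.

It suffices to prove the second at $Q=I$. Rotating coordinates by $\pi/4$ gives the perpendicular geodesic and replaces $C_{12}$ by $\pm\frac12(C_{11}-C_{22})$. Add the two inequalities and use $|C^\circ|^2=2C_{12}^2+\frac12(C_{11}-C_{22})^2$. ∎

**Proposition 3.2.** *If $\nu$ is compactly supported, nonatomic and singular, then $\mathcal E^\infty_\nu(Q)=\infty$ for every $Q\in\mathbb H$.*

*Proof.* By invariance we may take $Q=I$. Suppose that $\mathcal E^\infty_\nu(I)<\infty$.

**Step 0: the filtering equations.** Let $X\sim\nu$, let $W$ be an independent planar Brownian motion, and put $Y_t=tX+W_t$. Let $(\mathcal F_t)$ be the filtration of $Y$. The conditional law of $X$ given $\mathcal F_t$ has the following density with respect to $\nu$:
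$$L_t(x)=Z_t^{-1}e^{\langle Y_t,x\rangle-t|x|^2/2},$$
where $Z_t$ is the normalizing constant. Let $m_t$, $\Sigma_t$ and $S_t$ be its mean, covariance and third central moment tensor. They are bounded, and $S_{ijk}$ is symmetric in all indices.

The process $\beta_t=Y_t-\int_0^tm_r\,dr$ is an $(\mathcal F_t)$-Brownian motion. Itô's formula gives the standard equations (see [El, EM])
$$d\log Z=\langle m,dY\rangle-\tfrac12|m|^2dt,\qquad dL(x)=L(x)\langle x-m,d\beta\rangle,$$
$$dm=\Sigma\,d\beta,\qquad d\Sigma_{ij}=\sum_kS_{ijk}\,d\beta_k-(\Sigma^2)_{ij}\,dt .$$

Put
$$C=t\Sigma,\qquad c=\tfrac12\operatorname{tr}C,\qquad R=C^\circ,\qquad q=|R|^2 .$$
Positivity of $C$ gives $q\le2c^2$. Also $\mathbb Ec_t\le\frac t2\mathbb E|X-Y_t/t|^2=1$. By (3.2), $\mathbb Eq_t=e_\nu(t^{-1}I)$, so our assumption says
$$\mathbb E\int_1^\infty q\,\frac{dt}t<\infty. \tag{3.3}$$

Define $n_k=\frac t2(S_{11k}+S_{22k})$ and $(M_k)_{ij}=tS_{ijk}-n_k\delta_{ij}$. The drift of $C$ is $(C-C^2)/t$, and $C^2=(c^2+q/2)I+2cR$. Therefore
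$$dc=\langle n,d\beta\rangle+\Big(c-c^2-\frac q2\Big)\frac{dt}t,\qquad dR=\sum_kM_k\,d\beta_k+(1-2c)R\,\frac{dt}t. \tag{3.4}$$
All coefficients are bounded on compact subintervals of $[1,\infty)$. So the stochastic integrals in Steps 1 and 2 are martingales.

**Step 1: the noise in $c$ is small.** We claim that
$$\mathbb E\int_1^\infty\frac{|n|^2}{(1+c)^3}\,dt<\infty. \tag{3.5}$$
Let $V=q/(1+c)$ and $H_k=M_k-n_kR/(1+c)$. By (3.4), the drift of $V$ is
$$\frac{|H_1|^2+|H_2|^2}{1+c}+\frac qt\left(\frac{2(1-2c)}{1+c}-\frac{c-c^2-q/2}{(1+c)^2}\right).$$
The expression in parentheses is at least $-5$.

We have $(H_k)_{ij}=tS_{ijk}-n_kJ_{ij}$, where $J=(I+C)/(1+c)\ge I/(1+c)$. Put $n^\perp=(-n_2,n_1)$. Symmetry of $S$ gives
$$(H_2)_{i1}-(H_1)_{i2}=(Jn^\perp)_i\qquad(i=1,2).$$
It follows that $|H_1|^2+|H_2|^2\ge\frac12|Jn^\perp|^2\ge\frac12|n|^2(1+c)^{-2}$.

Thus the drift of $V$ is at least $\frac12|n|^2(1+c)^{-3}-5q/t$. Since $0\le\mathbb EV_t\le2\mathbb Ec_t\le2$, (3.5) follows from (3.3).

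**Step 2: $c$ converges to $0$ or $1$.** Put
$$u(c)=c+\frac4{1+c},\qquad \omega(c)=\frac{c(1-c)^2(c+3)}{(1+c)^2}.$$
On $[0,\infty)$ we have $|u'|\le3$, $u''=8(1+c)^{-3}$ and $(c-c^2)u'=-\omega$. Itô's formula gives
$$u(c_t)+\int_1^t\omega(c_r)\frac{dr}r=u(c_1)+N_t+\Lambda_t,$$
where $N$ is a martingale and
$$\Lambda_t=\int_1^t\Big(\frac{4|n|^2}{(1+c)^3}-\frac{u'(c)q}{2r}\Big)dr .$$
By (3.3) and (3.5), the total variation of $\Lambda$ is integrable. Since $u,\omega\ge0$, the martingale $N$ is bounded below by an integrable random variable. Hence it converges almost surely.

Consequently, almost surely, $\int_1^\infty\omega(c)\,dt/t<\infty$ and $u(c_t)$ has a finite limit. The function $u$ is proper and at most two-to-one, and $c_t$ is continuous. So $c_t$ converges, necessarily to a zero of $\omega$.

Now $\operatorname{tr}\Sigma=2c/t$ and $|C-I|^2=2(c-1)^2+q$. Hence, almost surely, one of the following events occurs:
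$$\Omega_0=\Big\{\int_0^\infty\operatorname{tr}\Sigma\,dt<\infty\Big\},\qquad \Omega_1=\Big\{\int_1^\infty|C-I|^2\frac{dt}t<\infty\Big\}.$$
We show that both are null. We use the fact that a continuous local martingale converges almost surely on the event that its total quadratic variation is finite.

**Step 3: $\Omega_0$ is null because $\nu$ is nonatomic.** Let $\sigma$ be the first time at which $\int_0^t\operatorname{tr}\Sigma$ reaches $K$. Conditioning on $\mathcal F_t$ gives $\mathbb E\int_0^\sigma|X-m|^2dt\le K$. Letting $K\to\infty$, we get $\int_0^\infty|X-m|^2dt<\infty$ almost surely on $\Omega_0$.

In the filtration generated by $X$ and $W$, the formula for $d\log Z$ gives
$$\log L_t(X)=\int_0^t\langle X-m,dW\rangle+\tfrac12\int_0^t|X-m|^2dr .$$
So $L_t(X)$ has a finite limit almost surely on $\Omega_0$.

On the other hand, conditioning on $\mathcal F_t$ gives, for all $K,\varepsilon>0$,
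$$\mathbb P(L_t(X)\le K)\le\mathbb P(|X-Y_t/t|\ge\varepsilon)+K\sup_y\nu(B(y,\varepsilon)).$$
The first term tends to zero as $t\to\infty$. The second tends to zero with $\varepsilon$, since $\nu$ has no atoms. Thus $L_t(X)\to\infty$ in probability, and $\mathbb P(\Omega_0)=0$.

**Step 4: $\Omega_1$ is null because $\nu$ is singular.** Put
$$w_t=tm_t-Y_t,\qquad \rho_t=p^\nu_{I/t}(Y_t/t)=\frac t{2\pi}e^{-|Y_t|^2/(2t)}Z_t .$$
Itô's formula gives
$$dw=(C-I)\,d\beta,\qquad d\log\rho=\langle w/t,d\beta\rangle+\tfrac12|w/t|^2dt .$$
Let $\sigma$ now be the first time at which $\int_1^t|C-I|^2dr/r$ reaches $K$. By the Itô isometry and Fubini's theorem,
$$\mathbb E\int_1^\sigma\frac{|w_t|^2}{t^2}dt\le\int_1^\infty\frac{\mathbb E|w_{t\wedge\sigma}|^2}{t^2}dt=\mathbb E|w_1|^2+\mathbb E\int_1^\sigma|C-I|^2\frac{dr}r<\infty .$$
Hence, almost surely on $\Omega_1$, we have $\int_1^\infty|w/t|^2dt<\infty$, and $\rho_t$ has a finite limit.

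But $Y_t/t$ has density $p^\nu_{I/t}$. So for every open set $O$,
$$\mathbb P(\rho_t\le K)\le\mathbb P(Y_t/t\notin O)+K\operatorname{Leb}(O).$$
By singularity, we can choose $O$ of arbitrarily small area with $\nu(O)=1$. Since $Y_t/t\to X$, it follows that $\rho_t\to\infty$ in probability. Thus $\mathbb P(\Omega_1)=0$.

Steps 3 and 4 contradict Step 2. ∎

## 4. Proof of Theorem C

For any probability measure $\mu$ on $\mathbb R^2$, and for $x\in\mathbb R^2$ and $Q\in\mathbb H$, define
$$F^{T,\mu}_x(Q)=-\int_0^T\big(\gamma_{e^{-s}Q}*\log p^\mu_{e^{-s}Q}\big)(x)\,ds .$$
This is finite and continuous in $x$, because $|\log p^\mu_Q|$ grows at most quadratically, locally uniformly in $Q$. Write
$$F^{T,\mu}_x(P,Q)=F^{T,\mu}_x(P)-F^{T,\mu}_x(Q).$$

**Lemma 4.1.** *Let $\nu\le K\mu$ be a compactly supported probability measure. For all $P,Q\in\mathbb H$ and all $T>0$,*
$$\Big|\int F^{T,\mu}_x(P,Q)\,d\nu(x)-\big(\Phi^T_\nu(P)-\Phi^T_\nu(Q)\big)\Big|\le d(P,Q)\log K .$$

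*Proof.* The relative entropy $D(Q)=\int p^\nu_Q\log(p^\nu_Q/p^\mu_Q)$ lies in $[0,\log K]$. It is nonincreasing in the covariance, since convolution decreases relative entropy. By Fubini's theorem,
$$\int F^{T,\mu}_x(Q)\,d\nu(x)=\Phi^T_\nu(Q)+\int_0^TD(e^{-s}Q)\,ds .$$
With $d=d(P,Q)$, inequality (3.1) gives
$$\int_0^TD(e^{-s}P)\,ds\le\int_d^{T+d}D(e^{-s}Q)\,ds\le\int_0^TD(e^{-s}Q)\,ds+d\log K .$$
The same holds with $P$ and $Q$ exchanged. ∎

From now on, $\mu$ and $\Gamma$ are as in Theorem C, and $F^T=F^{T,\mu}$.

**Lemma 4.2.** *For $g\in\Gamma$ and $P,Q\in\mathbb H$, the functions*
$$R_T(x)=F^T_{gx}(g\cdot P,g\cdot Q)-F^T_x(P,Q)$$
*are bounded in $\mu$-probability, uniformly in $T$.*

*Proof.* Put $\mu'=(g^{-1})_*\mu$, which is equivalent to $\mu$. A change of variables gives $F^T_{gx}(g\cdot P,g\cdot Q)=F^{T,\mu'}_x(P,Q)$.

Given $\delta>0$, choose $K$ and a bounded Borel set $\Omega$ with $\mu(\Omega)>1-\delta$ and $d\mu/d\mu'\le K$ on $\Omega$. Suppose $U\subset\Omega$ has $\mu(U)\ge\delta$, and put $\nu=\mu|_U/\mu(U)$. Then $\nu\le\mu/\delta$ and $\nu\le K\mu'/\delta$. Two applications of Lemma 4.1 give
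$$\Big|\int R_T\,d\nu\Big|\le M:=d(P,Q)\log(K/\delta^2).$$
So each of the two sets $\Omega\cap\{\pm R_T>M\}$ has measure less than $\delta$. Therefore $\mu(|R_T|>M)<3\delta$ for every $T$. ∎

**Lemma 4.3.** *Let $E\subset\mathbb H$ be finite, and let $Q$ be an interior point of its geodesic convex hull. Then $\max_{P\in E}F^T_x(P,Q)\to+\infty$ in $\mu$-probability as $T\to\infty$.*

*Proof.* Otherwise there are $T_n\to\infty$, constants $M,\delta>0$, and Borel sets $U_n$ in a fixed ball, such that $\mu(U_n)\ge\delta$ and
$$F^{T_n}_x(P,Q)\le M\qquad(x\in U_n,\ P\in E).$$
Put $\nu_n=\mu|_{U_n}/\mu(U_n)$. After passing to a subsequence, $\nu_n$ converges weakly to a compactly supported probability measure $\nu\le\mu/\delta$. In particular, $\nu$ is nonatomic and singular.

Let $\Psi_n=\Phi^{T_n}_{\nu_n}+\frac12d(Q,\cdot)^2$. By Lemma 4.1, the numbers $\max_E\Psi_n-\Psi_n(Q)$ are bounded above.

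The Hessian of $\frac12d(Q,\cdot)^2$ dominates the metric. So Lemma 3.1 shows that $\Psi_n$ is convex and $\Delta\Psi_n\ge\mathcal E^{T_n}_{\nu_n}$. Choose a closed disc $\mathbb D$ centred at $Q$ inside the convex hull of $E$, and let $\mathsf g$ be its positive Green function with pole $Q$. Convexity and Green's formula give
$$\max_E\Psi_n-\Psi_n(Q)\ \ge\ \operatorname*{mean}_{\partial\mathbb D}\Psi_n-\Psi_n(Q)=\int_{\mathbb D}\mathsf g\,\Delta\Psi_n\ \ge\ \int_{\mathbb D}\mathsf g\,\mathcal E^{T_n}_{\nu_n}.$$
We have $e_{\nu_n}\to e_\nu$ pointwise. By Fatou's lemma and Proposition 3.2, the right-hand side tends to infinity. This is a contradiction. ∎

*Proof of Theorem C.* Choose a countable dense $\Gamma$-invariant set $\mathcal D\subset\mathbb H$. The group acts on the compact metrizable space $\mathcal K=[-\infty,\infty]^{\mathcal D\times\mathcal D}$ by
$$(gk)(P,Q)=k(g^{-1}\cdot P,g^{-1}\cdot Q).$$
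Let $\mathcal K_0$ be the set of $k$ such that, for every nonempty finite $E\subset\mathcal D$:

- (a) some $P\in E$ satisfies $k(P,Q)\le0$ for all $Q\in E$;
- (b) $\max_{P\in E}k(P,Q)\ge1$ for every $Q\in\mathcal D$ interior to the convex hull of $E$.

This set is closed and invariant.

*An equivariant map to $\operatorname{Prob}(\mathcal K_0)$.* Enumerate the pairs $(E,Q)$ occurring in (b). By Lemma 4.3, we can choose $T_n$ so that $\max_{P\in E}F^{T_n}_x(P,Q)\ge n$ for the first $n$ pairs, outside a set of measure at most $1/n$. Define $k_n:\mathbb R^2\to\mathcal K$ by
$$k_n(x)(P,Q)=\tfrac1nF^{T_n}_x(P,Q).$$
Every $k_n(x)$ satisfies (a): take $P$ minimizing $F^{T_n}_x$ on $E$. Each instance of (b) holds with probability tending to one.

Pass to a subsequence along which $f\circ k_n$ converges weak\* in $L^\infty(\mu)$ for every $f\in C(\mathcal K)$. By the Riesz representation theorem, the limits have the form $x\mapsto\int f\,d\theta_x$ for a measurable family of probability measures $\theta_x$. Since $\mathcal K_0$ is defined by countably many closed conditions, $\theta_x(\mathcal K_0)=1$ almost everywhere.

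By Lemma 4.2, each coordinate of $k_n(gx)-gk_n(x)$ tends to zero in probability. Hence so does $f(k_n(gx))-f(gk_n(x))$ for each $f\in C(\mathcal K)$. Composition with $g$ is weak\* continuous on $L^\infty(\mu)$ by quasi-invariance. Therefore $\theta_{gx}=g_*\theta_x$ almost everywhere.

*An equivariant map from $\mathcal K_0$ to $\operatorname{Prob}(\mathbb P^1)$.* Use the closed Klein disc $\overline{\mathbb H}$, consisting of nonzero positive semidefinite matrices up to positive scalars. Its geodesics are straight segments, and its boundary is $\mathbb P^1$. For $k\in\mathcal K_0$ put
$$L_k(Q)=\{P\in\mathcal D:k(P,Q)\le0\},\qquad Z(k)=\bigcap_{Q\in\mathcal D}\overline{\operatorname{conv}}\,L_k(Q)\subset\overline{\mathbb H}.$$
By (a) and compactness, $Z(k)$ is a nonempty compact convex set.

Suppose it has nonempty interior. Then some $Q\in\mathcal D$ is interior to $\overline{\operatorname{conv}}\,L_k(Q)$, and hence to the convex hull of a finite subset of $L_k(Q)$. This contradicts (b). So $Z(k)$ is a segment, possibly reduced to a point.

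The map $k\mapsto Z(k)$ is equivariant. It is Borel for the Hausdorff metric, since it is built from finite convex hulls by increasing limits and a countable intersection.

To each point of $\overline{\mathbb H}$ attach its visual measure on $\mathbb P^1$, which is the Dirac mass for a boundary point. Let $\zeta_k$ be the average of the visual measures of the two endpoints of $Z(k)$. Then $k\mapsto\zeta_k$ is Borel and equivariant, and
$$\eta_x=\int\zeta_k\,d\theta_x(k)$$
is the required map. ∎

## 5. Proof of Theorem B

Let $G_0=GL_2(\mathbb Z)$, $A=C(\mathbb T^2)$ and $\Pi=\mathbb Q^2/\mathbb Z^2$. The set $\Pi$ is exactly the set of $G_0$-periodic points, since a point fixed by a power of a hyperbolic matrix is torsion.

**Lemma 5.1.** *Let $\mu$ be a $G_0$-quasi-invariant probability measure on $\mathbb T^2$, singular to Haar measure, with $\mu(\Pi)=0$. Then there is a $G_0$-equivariant ucp map $C(\mathbb P^1)\to L^\infty(\mu)$.*

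*Proof.* It suffices to find an equivariant measurable map $\mathbb T^2\to\operatorname{Prob}(\mathbb P^1)$. We treat the nonatomic and atomic parts separately.

Lift the nonatomic part periodically to $\mathbb R^2$, and replace the lift by an equivalent probability measure. Apply Theorem C with $\Gamma=\mathbb Z^2\rtimes G_0$. The resulting map is $\mathbb Z^2$-invariant, so it descends to the torus.

The atoms form countably many orbits. It suffices to show that the stabilizer of each $x\notin\Pi$ fixes a point of $\mathbb P^1$. The group $x^\perp=\{m\in\mathbb Z^2:\langle m,x\rangle\in\mathbb Z\}$ has rank at most one. If $gx=x$, then $(g^{\mathsf T}-I)\mathbb Z^2\subset x^\perp$. So the stabilizer is trivial if $x^\perp=0$, and otherwise it preserves the line orthogonal to $x^\perp$. ∎

*Proof of Theorem B.* In (2.3), applied to $G_0$, choose the family so that it includes Haar measure and the uniform measures on all finite orbits. Let $z_0\in A^{**}$ be the projection onto these factors. Applying Lemma 5.1 to the remaining factors gives an equivariant ucp map
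$$\Theta:C(\mathbb P^1)\to(1-z_0)A^{**}.$$

Let $G\le G_0$. Its action on $\mathbb P^1$ is topologically amenable, because $G$ is discrete in $GL_2(\mathbb R)$ and the upper triangular subgroup is amenable [BO, §5.4]. Thus there are finitely supported functions $\xi_i:G\to C(\mathbb P^1)_+$ satisfying (2.1) with convergence in norm.

Put $\xi_i'(h)=\Theta(\xi_i(h)^2)^{1/2}$. Then $\sum_h\xi_i'(h)^2\le1$, and Cauchy–Schwarz gives
$$1\ge\sum_h\xi_i'(gh)\,\alpha_g(\xi_i'(h))\ge\Theta\Big(\sum_h\xi_i(gh)\,\alpha_g(\xi_i(h))\Big)\to1 .$$
So $G$ acts amenably on $(1-z_0)A^{**}$.

The uniform measures on finite $G_0$-orbits belong to $\mathcal T$. So does Haar measure, as the limit of the uniform measures on $N^{-1}\mathbb Z^2/\mathbb Z^2$. Hence $z_0\le z$, and the action is amenable off periodic traces.

Applying Lemmas 2.3 and 2.1 to $G_0$, we obtain a $G_0$-equivariant ucp map $\ell^\infty(\Pi)\to A^{**}$ sending $f|_\Pi$ to $f$.

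Now let any group $G$ act on $\mathbb Z^2$, and suppose $C^*(G)$ has the LLP. The dual action on $\mathbb T^2$ factors through $G_0$, so this map is $G$-equivariant. By Lemmas 2.1 and 2.2, the representations $\kappa_O\otimes\sigma$ separate the points of $A\rtimes G=C^*(\mathbb Z^2\rtimes G)$. Here $O$ ranges over the $G$-orbits in $\Pi$, and $\sigma$ over any family separating the points of $C^*(G)$.

Each $\kappa_O$ represents $\mathbb Z^2\rtimes G$ by monomial matrices whose nonzero entries are roots of unity of bounded order. So it has finite image. Therefore $\kappa_O\otimes\sigma$ is finite-dimensional when $\sigma$ is, and has finite image when $\sigma$ does. This proves both "if" statements. The converses follow from $C^*(G)\subset C^*(\mathbb Z^2\rtimes G)$.

Finally, $SL_2(\mathbb Z)$ is finitely generated and virtually free. So it has FD and its C\*-algebra has the LLP [LS, FW]. ∎

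## 6. Proof of Theorem D

Let $\varepsilon=\sqrt2-1$, and let a prime denote Galois conjugation in $\mathbb Q(\sqrt2)$. Put
$$a=\begin{pmatrix}1&\varepsilon\\0&1\end{pmatrix},\qquad b=\begin{pmatrix}1&0\\\varepsilon&1\end{pmatrix},\qquad S=\{a^{\pm1},b^{\pm1}\}.$$
Since $|\varepsilon'|>2$, ping-pong applied to $a',b'$ shows that $a,b$ freely generate a group $F\cong F_2$.

Let $F$ act on $\mathbb R^2\times\mathbb R^2$ by $g(v,w)=(gv,g'w)$. It preserves the lattice $\Lambda=\{(v,v'):v\in\mathbb Z[\sqrt2]^2\}$, so it acts on $X=\mathbb R^4/\Lambda$. Torsion points are periodic and dense. Conversely, every periodic point is torsion, because $ab$ and $a'b'$ are both hyperbolic.

Let $T=\frac14\sum_{g\in S}\delta_g$. Choose an open ball $U$ about $0\in\mathbb R^4$ such that $U\cup\bigcup_{g\in S}gU$ injects into $X$. We construct $f\in C(X)$ such that finite-dimensional representations do not attain the norm of $fTf$, even approximately.

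*Lower bound.* The equivariant map $\mathbb R^2\times\{0\}\to X$ gives a covariant representation on $L^2(\mathbb R^2)$. For the unit vector $\xi(v)=\pi^{-1/2}e^{-|v|^2/2}$, a Gaussian integral gives
$$\langle T\xi,\xi\rangle=\frac2{\sqrt{4+\varepsilon^2}}>\frac{\sqrt3}2 .$$
The strict inequality persists for some unit vector with compact support in $\mathbb R^2\setminus\{0\}$. Dilations commute with $F$, so we may assume that this support lies in $U\setminus\{0\}$.

Choose $f\in C_c(U\setminus\{0\})$ with $0\le f\le1$ and $f=1$ on this support. Regard $f$ as a function on $X$. Then $\|fTf\|>\sqrt3/2$ in $C(X)\rtimes F$.

*Upper bound.* A finite-dimensional covariant representation decomposes as $H=\bigoplus_xH_x$ over finitely many periodic points, with $g$ mapping $H_x$ onto $H_{gx}$. Let $\eta=(\eta_x)$ be a unit vector, with $\eta_x=0$ at all other points.

On $Y=\mathbb Q\Lambda\setminus\{0\}$, define $\zeta(v)=f(v)\|\eta_{v+\Lambda}\|$ for $v\in U$, and $\zeta(v)=0$ otherwise. Then $\|\zeta\|_2\le1$. The choice of $U$ gives
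$$|\langle fTf\eta,\eta\rangle|\le\frac14\sum_{g\in S}\sum_{v\in Y}\zeta(v)\zeta(gv)\le\|T\|_{\ell^2(Y)} .$$

Each point of $Y$ has nonzero first component in $\mathbb R^2$, so its stabilizer in $F\subset SL_2(\mathbb R)$ is abelian. Hence $\ell^2(Y)$ is weakly contained in the regular representation of $F$, where $\|T\|=\sqrt3/2$ by Kesten's formula.

Thus the self-adjoint element $fTf$ has norm at most $\sqrt3/2$ in every finite-dimensional representation, and $C(X)\rtimes F$ is not RFD. ∎

## 7. A consequence for equivalence relations

We use the terminology of Conley and Miller [CM]. A relation is *measure reducible* to another if, for every Borel probability measure, its restriction to some conull Borel set is Borel reducible to the other. They left open whether the hyperfinite relation $E_0$ has a successor under measure reducibility among countable Borel equivalence relations.

**Corollary 7.1.** *The orbit relation $\mathcal R$ of $SL_2(\mathbb Z)$ on $\mathbb T^2$ is $\mu$-hyperfinite for every probability measure $\mu$ singular to Haar measure. It is a successor of $E_0$ under measure reducibility.*

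*Proof.* The atomic part of $\mu$ is carried by countably many orbits. The nonatomic part is absolutely continuous with respect to a nonatomic singular $G_0$-quasi-invariant measure. By Section 5, the action is amenable for that measure, so the relation is hyperfinite almost everywhere [CFW]. This proves the first assertion.

For Haar measure, $\mathcal R$ is not hyperfinite, since it comes from an essentially free measure-preserving action of a non-amenable group.

Suppose a countable Borel equivalence relation $\mathcal S$ is measure reducible to $\mathcal R$ and is not $\nu$-hyperfinite for some $\nu$. We must show that $\mathcal R$ is measure reducible to $\mathcal S$.

Choose a Borel reduction $\phi$ on a $\nu$-conull set. By the Lusin–Novikov theorem, the saturation $Y$ of its image is Borel, and $\mathcal R|_Y$ is Borel reducible to $\mathcal S$. If $Y$ were Haar null, the first assertion applied to $\phi_*\nu$ would make $\mathcal S$ $\nu$-hyperfinite. So $Y$ is Haar conull, by ergodicity.

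In particular, $\mathcal R|_Y$ is not smooth. Every hyperfinite relation is Borel reducible to every nonsmooth Borel equivalence relation (see [CM, Part I]). Apply this to a disjoint union of continuum many copies of $E_0$. We find uncountably many disjoint invariant Borel subsets of $Y$ on which $\mathcal R$ is not smooth.

Given any probability measure $\mu$ on $\mathbb T^2$, one of these sets, say $N$, is $\mu$-null. By the first assertion, $\mathcal R|_{\mathbb T^2\setminus Y}$ is hyperfinite off a $\mu$-null set, and there it reduces to $\mathcal R|_N$. Combine this reduction with the identity on $Y\setminus N$. This reduces $\mathcal R$, on a $\mu$-conull set, to $\mathcal R|_Y$ and hence to $\mathcal S$. ∎
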